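\documentclass[10pt]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newdefinition{definition}{Definition}[section]
\newenvironment{proof}[1][Proof]{\noindent\textsc{#1.} }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\dom}{\mathop{\rm dom}}
\newcommand{\tr}{\mathop{\rm Tr}}
\newcommand{\negl}{O(T^{-\infty})}
\journal{}

\begin{document}
\begin{frontmatter}

\title{Entire solutions of non-local KPP equations. Classification and Liouville theorems}
\author{Claude}
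\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solutions $0\le u\le1$, defined for all $t\in\R$, of
\[
\partial_tu=\mathcal Lu+f(u),
\]
where $\mathcal L$ is a non-degenerate L\'evy operator on $\R^N$ and $f$ is of KPP type. If the L\'evy measure is symmetric, or has some exponential moment, the solutions other than $1$ correspond homeomorphically to the finite measures on a compact set determined by the Hamiltonian of $\mathcal L$. Critical fronts and Hamiltonians with infinite values are included. If there is no exponential moment in any direction, as for the fractional Laplacian, every entire solution is independent of $x$.

\medskip
\noindent\textbf{R\'esum\'e}\\
Nous classifions les solutions enti\`eres d'\'equations de KPP associ\'ees \`a un op\'erateur de L\'evy non d\'eg\'en\'er\'e. Si la mesure de L\'evy est sym\'etrique, ou poss\`ede un moment exponentiel, les solutions autres que $1$ sont param\'etr\'ees par les mesures finies sur un compact d\'etermin\'e par le hamiltonien. En l'absence de tout moment exponentiel, elles ne d\'ependent que du temps.
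\end{abstract}

\begin{keyword}
Non-local diffusion \sep KPP equation \sep entire solutions \sep large deviations \sep L\'evy operators.
\MSC 35B08 \sep 35K57 \sep 47G20 \sep 60F10 \sep 60G51
\end{keyword}
\end{frontmatter}

\section{Introduction}

This paper is about the equation
\begin{equation}\label{eq:0}
\partial_tu=\tr(AD^2u)+B\cdot Du+\int_{\R^N}\big\{u(x+y)-u(x)-(Du\cdot y)\mathbf 1_{|y|<1}\big\}\d\nu(y)+f(u),
\end{equation}
where $A\ge0$ and $B$ are constant, $\nu$ is a L\'evy measure, and $f$ is a KPP nonlinearity such as $u(1-u)$, normalized by $f'(0)=1$. We write $\mathcal L$ for the linear operator on the right. A solution $u:\R\times\R^N\to[0,1]$ is called \emph{entire}. Travelling fronts are entire, and so are the large-time limits of solutions of the Cauchy problem.

Our aim is to find all of them. The answer is expressed through the Hamiltonian
\[
H(p)=Ap\cdot p+B\cdot p+\int\big(\e^{p\cdot y}-1-(p\cdot y)\mathbf 1_{|y|<1}\big)\d\nu(y)\in(-\infty,+\infty].
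\]
In short, every entire solution other than $1$ is, in exactly one way, a nonlinear superposition of planar fronts whose exponents lie in
\begin{equation}\label{eq:K}
K=\{p:\ H(p)<\infty,\ p\cdot DH(p)-H(p)\le1\}.
\end{equation}

\medskip
\noindent\textbf{Typical examples -} Three cases should be kept in mind. For the convolution operator $J*u-u$ with compactly supported $J$, the Hamiltonian is finite but the equation does not regularize. For tempered stable kernels $c\,\e^{-|y|}|y|^{-N-s}$, $0<s<2$, the Hamiltonian is infinite outside the closed unit ball, and $K$ may reach the boundary of that ball. For the fractional Laplacian, $K=\{0\}$.

\medskip
\noindent\textbf{Existence and uniqueness of entire solutions -} For $\mathcal L=\Delta$, Hamel and Nadirashvili \cite{HN1,HN2} constructed entire solutions by mixing planar fronts. They characterized those which are supercritical as $t\to-\infty$, and conjectured that their family is dense in the set of all entire solutions. That conjecture is the subject of the recent work of Guo, Wang and Zhou \cite{GWZ}, and we claim nothing new for the Laplacian.

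For non-local operators, uniqueness of \emph{planar} fronts is known under various conditions on the kernel \cite{CC,CDM,FKT}. Fat tails are known to rule out planar fronts \cite{Ga,CR}, and some one-dimensional entire solutions are constructed in \cite{LSW}. We know of no published classification of entire solutions, or of non-planar fronts, when $\nu\ne0$.

\medskip
\noindent\textbf{Large deviations -} Our setting follows that of Br\"andle and Chasseigne \cite{BC}, who estimate the error made by restricting a linear L\'evy equation to a large ball. They show that the logarithm of this error, at large scales, solves a Hamilton--Jacobi equation with Hamiltonian $H$. It is therefore given by the Lax--Oleinik formula for the Lagrangian $L=H^*$, and infinite values of $H$ act as a constraint on its gradient. They also treat the KPP Cauchy problem in this way; for local equations see \cite{ES}.

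A similar picture holds for $\ln u$ as $t\to-\infty$. Seen from a suitable random path, $\ln u$ converges to a linear solution of the Hamilton--Jacobi equation, with gradient constrained to $K$. The Lax--Oleinik function $t(1-L(x/t))$ then defines a cone inside which \eqref{eq:0} is almost a linear Dirichlet problem.

Several classical probabilistic tools are used. The change of measure along a path and the associated random walk come from the study of planar fronts and of the smoothing transform \cite{Ha,BK,ABM}. The way exponentials appear follows Choquet and Deny \cite{CD}, and treating saturation as an absorbing barrier goes back to Bramson \cite{Br}. Our measure $\U$ is akin to those of \cite{BD,NRY}, and Lemma~\ref{lem:cyclic} is a ballot identity \cite{Ta}.

\medskip
\noindent\textbf{Notations -} $Y$ is the L\'evy process generated by $\mathcal L$, so that $\E\,\e^{p\cdot Y_t}=\e^{tH(p)}$, and $\xi_t=(t,Y_t)$. Points of $\R\times\R^N$ are denoted by $a,b$. We identify $x\in\R^N$ with $(0,x)$ and put $v^a=v(a+\cdot)$. We write $B_r$ for the ball of radius $r$ about $0$, $\dom H=\{H<\infty\}$ and $L(q)=\sup_p\{p\cdot q-H(p)\}$. For a measure $\pi$, $\pi[X;E]$ means $\int_EX\d\pi$. Constants $c,C>0$ may change from line to line.

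\medskip
\noindent\textbf{Main results -} Theorem~\ref{thm:general} requires nothing of the tail of $\nu$. It gives a sharp Harnack inequality, and shows that entire solutions do not depend on $x$ when $\dom H=\{0\}$.

Theorem~\ref{thm:main} applies in particular to every symmetric $\nu$ and to every $\nu$ with an exponential moment. It states that the formula
\begin{equation}\label{eq:formula}
\int_K\e^{p\cdot x+(1+H(p))t}\d\mu(p)=\lim_{n\to\infty}\e^{n}\,\E\Big[\big(1-L(Y_n/n)\big)^+\,u(t-n,x+Y_n)\Big]
\end{equation}
defines a homeomorphism $u\mapsto\mu$ from the entire solutions $u\not\equiv1$ onto the finite nonnegative measures on $K$. This proves the non-local form of the Hamel--Nadirashvili conjecture and classifies all travelling fronts. Three difficulties are specific to non-local operators:
\begin{enumerate}
\item \textit{No regularizing effect:} there is no local Harnack inequality to start from. We derive a global one from the fact that $u$ is bounded and entire.
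\item \textit{Infinite Hamiltonians:} $K$ may meet the boundary of $\dom H$, where sharp heat kernel asymptotics are not available.
\item \textit{Critical exponents:} when equality holds in \eqref{eq:K}, the relevant random walk is centred and may have infinite variance. We replace Gaussian estimates by exchangeability.
\end{enumerate}

\noindent\textbf{Organization -} Section~\ref{sect:prelim} contains the hypotheses and basic tools. Section~\ref{sect:general} deals with arbitrary tails. Section~\ref{sect:exp} constructs $\mu$ for exponentially decaying kernels, and Section~\ref{sect:class} completes the classification. Examples and travelling fronts are discussed in Section~\ref{sect:comments}.

\section{Preliminaries}\label{sect:prelim}

Let $J$ be the density of the absolutely continuous part of $\nu$. Two assumptions are always in force.

\medskip
\textbf{Hypothesis 1.} Either $A$ is positive definite, or $J\ge2c_0$ on $B_{2\rho}$ for some $c_0>0$ and $\rho\in(0,1)$.

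\medskip
\textbf{Hypothesis 2.} $f(u)=u(1-g(u))$ is Lipschitz on $[0,1]$. The function $g$ is continuous and strictly increasing, $g(0)=0$, $g(1)=1$, and for some $\alpha>0$ the quotient $g(u)/u^\alpha$ has a finite positive limit at $0$.

\medskip
This covers $u(1-u^\alpha)$, and all concave $C^2$ nonlinearities with $f''(0)<0$. It implies
\begin{equation}\label{eq:g}
cu^\alpha\le g(u)\le Cu^\alpha,\qquad g(u)-g(\gamma u)\ge c(\gamma)g(u)\quad\text{for }0<\gamma<1 .
\end{equation}
For the classification we add:

\medskip
\textbf{Hypothesis 3.} The origin lies in the relative interior of the convex set $\dom H$.

\medskip
This holds if $\nu$ is symmetric, if $\int_{|y|>1}\e^{\delta|y|}\d\nu<\infty$ for some $\delta>0$, or if $\dom H=\{0\}$. For standard facts on L\'evy processes we refer to \cite{Sa}.

\subsection{Solutions of the equation}

We realize $Y$ on the space $\Omega$ of c\`adl\`ag paths from $0$, with its canonical filtration $(\F_t)$ and shifts $\theta_t\omega=\omega(t+\cdot)-\omega(t)$. By Hypothesis 1, $Y$ has an independent summand which is either a non-degenerate Brownian motion or a compound Poisson process with jumps uniform in a ball. Hence $Y_s$ has full support for $s>0$, and
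\begin{equation}\label{eq:minor}
\P(Y_s\in\mathrm dy)\ge c(R)\d y\quad\text{on }B_R,\qquad \tfrac12\le s\le\tfrac52 .
\end{equation}
We reverse time and work with $v(t,x)=u(-t,x)$.

\begin{definition}
A continuous $u:\R\times\R^N\to[0,1]$ is an entire solution, and $v$ is called a \emph{solution}, if for all $a$ and $t>0$
\[
v(a)=\E\,v(a+\xi_t)+\E\int_0^tf(v(a+\xi_s))\d s .
\]
\end{definition}

This is Duhamel's formula for \eqref{eq:0}. Since $f$ is Lipschitz, the Cauchy problem is well posed in this sense and obeys the comparison principle. Integration by parts shows that
\[
D^v_t=\e^{t-G^v_t}v(\xi_t),\qquad\text{where }G_t^v=\int_0^tg(v(\xi_s))\d s\in[0,t],
\]
is a martingale. A similar formula holds for $1-v$. So if $v$ equals $0$ or $1$ at one point, it does so at all points with larger $t$, and then everywhere. All other solutions satisfy $0<v<1$ and are called \emph{nontrivial}. They have $\inf v=0$, since otherwise comparison with $u'=f(u)$ from the distant past gives $v\equiv1$.

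\subsection{Hamiltonians}

For $p\in\dom H$ put $\ell_p(t,x)=(1+H(p))t-p\cdot x$. Let $\P^p$ be the law with density $\e^{t-\ell_p(\xi_t)}$ on $\F_t$; under it $Y$ is again a L\'evy process. Its entropy per unit time relative to $\P$ is
\[
\I(p)=Ap\cdot p+\int\big((p\cdot y-1)\e^{p\cdot y}+1\big)\d\nu(y)=p\cdot DH(p)-H(p),
\]
where $p\cdot DH(p)$ is the left derivative of $s\mapsto H(sp)$ at $1$. The integral is infinite for $p\notin\dom H$, so $K=\{\I\le1\}$. For $p\in\dom H\setminus\{0\}$, the function $s\mapsto\I(sp)$ is continuous and strictly increasing from $[0,1]$ to $[0,\infty]$, and
\begin{equation}\label{eq:ray}
\frac{\mathrm d}{\mathrm ds}\,\frac{1+H(sp)}s=\frac{\I(sp)-1}{s^2},\qquad0<s<1 .
\end{equation}

\begin{lem}\label{lem:K}
$K$ is compact and star-shaped about $0$, and $H$ is continuous on $K$. The function $\Lambda=\min_{p\in K}\ell_p$ is superadditive, and
\[
\Lambda(t,x)^+=t\big(1-L(x/t)\big)^+\qquad\text{for }t>0 .
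\]
\end{lem}

\begin{proof}
$\I$ is lower semicontinuous by Fatou's lemma, coercive by Hypothesis 1, and increasing along rays. The bound $\I\le1$ makes the functions $\e^{p\cdot y}$, $p\in K$, uniformly $\nu$-integrable on $\{|y|\ge1\}$. This gives the continuity of $H$.

Clearly $\Lambda(1,q)\ge1-L(q)$, so it remains to prove equality when $\Lambda(1,q)\ge0$. Let $p\in\dom H\setminus K$ and choose $s<1$ with $\I(sp)=1$. By \eqref{eq:ray}, $\ell_p(1,q)\ge\ell_{sp}(1,q)/s\ge\Lambda(1,q)$.
\end{proof}

We fix $C_0$ such that $|\ell_p(a)|\le C_0|a|$ for all $p\in K$.

\subsection{Measures on paths}

For a nontrivial $v$, let $\W_v$ be the measure on $\Omega$ equal to $D_t^v\,\P$ on each $\F_t$. Its mass is $v(0)$. Given $\F_t$, the law of $\theta_t\omega$ is $\W_{v^a}/v(a)$ with $a=\xi_t$.

\begin{lem}\label{lem:freq}
If $\varphi$ is $\F_1$-measurable, then $\W_v$-a.e.
\[
\limsup_{n\to\infty}\frac1n\sum_{k<n}\varphi\circ\theta_k\le1+\ln\E\,\e^\varphi .
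\]
\end{lem}

\begin{proof}
We have $\W_v\le\e^n\P$ on $\F_n$. By Chernoff's bound, the average exceeds the right-hand side by $\varepsilon$ on a set of measure at most $\e^{-\varepsilon n}$. Apply the Borel--Cantelli lemma.
\end{proof}

\begin{lem}\label{lem:comp}
Let $v,\tilde v$ be nontrivial and $M\ge1$. Then $\min\{1,M\tilde v(\xi_t)/v(\xi_t)\}$ converges $\W_v$-a.e., and the integral of its limit is at most $M\tilde v(0)$. In particular, if $\limsup M\tilde v(\xi_t)/v(\xi_t)\ge1$ $\W_v$-a.e., then $v(0)\le M\tilde v(0)$.
\end{lem}

\begin{proof}
$D^{\tilde v}/D^v$ is a $\W_v$-martingale. Hence $r_t=M\tilde v(\xi_t)/v(\xi_t)$ is a local martingale plus the drift $-r_t\,(g(v)-g(\tilde v))(\xi_t)\d t$. Where $r_t\le1$ we have $\tilde v\le v$, so the drift is nonpositive. By the Tanaka--Meyer formula, $\min\{1,r_t\}$ is a bounded supermartingale.
\end{proof}

\section{General behaviour}\label{sect:general}

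No condition on the tail of $\nu$ is made in this section.

\begin{theorem}\label{thm:general}
Under Hypotheses 1 and 2, every entire solution satisfies, for all $t,s\in\R$ and $x,y\in\R^N$,
\[
u(t+s,x+y)\le u(t,x)\,\max\Big\{1,\ \max_{p\in K}\e^{p\cdot y+(1+H(p))s}\Big\}.
\]
In particular $u$ is constant in the directions orthogonal to $\dom H$. If $\dom H=\{0\}$, the entire solutions are exactly the solutions of $u'=f(u)$ with values in $[0,1]$.
\end{theorem}

We first prove the inequality with a non-sharp constant. This lets us pass to the limit in the logarithm of $v$.

\subsection{A Harnack inequality}

\begin{proposition}\label{prop:harnack}
There is $C$ such that $v(a)\le Cv(a+b)$ for every solution $v$, every $a$, and $|b|\le1/2$.
\end{proposition}

\begin{proof}
Let $v$ be nontrivial. In Case 1, where $A$ is positive definite or $\int J=\infty$, the variable $Y_1$ has a density \cite[Theorem 27.7]{Sa}; we set $\eta=1$ and $\varepsilon=1/4$. In the remaining Case 2, let $\eta$ be the number of jumps during $[0,1]$ which fall outside a fixed Lebesgue-null set carrying the singular part of $\nu$. This is a Poisson variable; we set $\lambda_1=c_0|B_\rho|$ and $\varepsilon=\lambda_1/7$.

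In both cases $\P(Y_1\in\mathrm dy,\ \eta\ge1)$ has a density $h$. Let
\[
\mathcal E=\Big\{\sup_{s\le1}|Y_s|>R\Big\}\cup\{\eta>R\}\cup\{\eta\ge1,\ h(Y_1)>R\},\qquad\varphi=(1+\eta)\mathbf 1_{\mathcal E}.
\]
Fix $R$ so large that $\E\,\e^{2\varphi/\varepsilon}\le\e$. By Lemma~\ref{lem:freq}, for every $a$,
\begin{equation}\label{eq:exc}
\limsup\frac1n\sum_{k<n}\varphi\circ\theta_k\le\varepsilon\qquad\W_{v^a}\text{-a.e.}
\end{equation}
Define
\[
\bar v(a)=\int_{B_{2R+2}}\Big(v(a+(1,y))+\int_1^2v(a+(s,y))\d s\Big)\d y .
\]
Since $v\ge\E\,v(\cdot+\xi_s)$, \eqref{eq:minor} gives $\bar v(a)\le Cv(a+b)$ for $|b|\le1/2$. We claim that, for some $\delta>0$ depending only on the equation, the event
\[
Z_a=\{\bar v(a+\xi_k)\le\delta\,v(a+\xi_k)\text{ for all large integers }k\}
\]
is $\W_{v^a}$-null for a dense set of $a$. Lemma~\ref{lem:comp} with $M=\max\{1,C/\delta\}$ then proves the proposition for these $a$, and continuity extends it to all $a$.

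Under $\W_{v^a}$, the conditional probability given $\F_k$ that $\theta_k\omega\in\{\eta\ge1\}\setminus\mathcal E$ is at most $\e R\,(\bar v/v)(a+\xi_k)$. By the law of large numbers for bounded martingale differences and \eqref{eq:exc}, we get for small $\delta$
\begin{equation}\label{eq:few}
\limsup\frac{\eta_n}n\le\varepsilon+\e R^2\delta\le2\varepsilon\quad\text{a.e. on }Z_a,\qquad\text{where }\eta_n=\sum_{k<n}\eta\circ\theta_k .
\end{equation}

\textsc{Case 1:} here $\eta_n=n$ and $2\varepsilon<1$, so $Z_a$ is null.

\textsc{Case 2:} by translation, it suffices to show that $Z_x$ is null for almost every $x\in B_\rho$. Let $\bar g(a)$ be the mean of $g(v(a+y))$ over $y\in B_\rho$. Suppose neither $\theta_k\omega$ nor $\theta_{k+1}\omega$ lies in $\mathcal E$. Then the inequality $g(u)\le\varepsilon+Cu$ gives
\[
\int_{k+1}^{k+2}\bar g(\xi_s)\d s\le\varepsilon+C\bar v(x+\xi_k).
\]
The other $k$ have upper density at most $2\varepsilon$. So for small $\delta$,
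\begin{equation}\label{eq:smallabs}
\limsup\frac1n\int_0^n\bar g(\xi_s)\d s\le4\varepsilon\quad\text{a.e. on }Z_x .
\end{equation}

We now show that adding small jumps to such paths creates too much mass. Write $Y=Y'+Y''$ with independent summands, where $Y''$ is compound Poisson with intensity $c_0\mathbf 1_{B_{2\rho}}\d y$, of total rate $\lambda$. Since $J\ge2c_0$ on $B_{2\rho}$, the law of $Y'$ on $\F_n$ is at least $\e^{\lambda n}2^{-\eta_n}\P$.

Let $X_s=X_0+Y''_s$, with $X_0$ uniform in $B_\rho$. This process stays in $B_\rho$ up to time $n$ with probability $\e^{-(\lambda-\lambda_1)n}$. Conditioned on this, it is the stationary chain which is resampled uniformly in $B_\rho$ at rate $\lambda_1$. Denote by $\hat\E$ the expectation over this chain. Averaging the identity $v(x)=\E D_n^{v^x}$ over $B_\rho$, we find
\[
1\ge\e^{\lambda_1n}\,\E\Big[2^{-\eta_n}\,\hat\E\Big(\e^{\,n-\int_0^ng(v(\xi_s+X_s))\d s}\,v(\xi_n+X_n)\Big)\Big].
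\]
Given $X_n$, the variable $X_s$ is uniform except with probability $\e^{-\lambda_1(n-s)}$. Jensen's inequality, conditionally on $X_n$, and the bound $\e^nv(x+\xi_n)\ge D_n^{v^x}$ therefore give
\[
\frac1{|B_\rho|}\int_{B_\rho}\W_{v^x}\Big[\e^{\lambda_1n}\,2^{-\eta_n}\,\e^{-\int_0^n\bar g(\xi_s)\d s}\Big]\d x\le\e^{1/\lambda_1}.
\]
By \eqref{eq:few}, \eqref{eq:smallabs} and $\lambda_1=7\varepsilon$, the expression in brackets tends to $\infty$ a.e. on $Z_x$. Fatou's lemma proves the claim.
\end{proof}

\subsection{Passing to the limit along paths}

For $\omega\in\Omega$, let $p(\omega)$ be the point $p\in K$ such that the empirical laws of the increments $Y_{k+1}-Y_k$ converge weakly to $\P^p(Y_1\in\cdot)$. Set $p(\omega)=0$ if there is no such point. This variable does not depend on $v$, and $p\circ\theta_n=p$ for integers $n$.

\begin{proposition}\label{prop:structure}
Let $v$ be nontrivial. Then $G^v_\infty<\infty$ $\W_v$-a.e., so that $\U_v=\e^{G_\infty^v}\W_v$ is $\sigma$-finite and equivalent to $\W_v$. For each $b$,
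\begin{equation}\label{eq:cov}
\lim_{t\to\infty}\frac{v(b+\xi_t)}{v(\xi_t)}=\e^{-\ell_p(b)}\quad\W_v\text{-a.e.},\qquad\U_{v^b}=\e^{-\ell_p(b)}\,\U_v .
\end{equation}
Moreover, for every integer $n\ge0$ and measurable $\Psi\ge0$,
\begin{equation}\label{eq:product}
\int\Psi\big(p,\omega|_{[0,n]},\theta_n\omega\big)\d\U_v(\omega)=\int\E^{p(\omega')}\Big[\Psi\big(p(\omega'),Y|_{[0,n]},\omega'\big)\Big]\d\U_v(\omega').
\end{equation}
\end{proposition}

\begin{proof}
Put $r_t(b)=v(b+\xi_t)/v(\xi_t)$. By Proposition~\ref{prop:harnack}, $|\ln r_t(b)|\le C(1+|b|)$.

\textsc{Step 1: finiteness of $G^v_\infty$.} The $\W_v$-martingale
\[
D^{v^b}_t/D^v_t=r_t(b)\exp\big(G^v_t-G^{v^b}_t\big)
\]
converges, so $G^v_t-G^{v^b}_t$ is a.e. bounded above. By Lemma~\ref{lem:comp}, $\lim\min\{1,r_t(b)\}<1$ outside a set of measure at most $v(b)$. Where this limit is less than $1$, \eqref{eq:g} gives $g(v)-g(v^b)\ge c(\omega)g(v)$ along the path for large $t$, and so $G^v_\infty<\infty$. Since $\inf_bv(b)=0$, this holds almost everywhere.

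\textsc{Step 2: convergence of $r_t$.} By \eqref{eq:g} and Proposition~\ref{prop:harnack}, the event $\{G^{v^b}_\infty<\infty\}$ does not depend on $b$. It carries both $\W_v$ and $\W_{v^b}$, and on it the likelihood ratio above stays away from $0$ and $\infty$. Hence the two measures are equivalent, with density the limit of this ratio. Thus $r_t(b)$ has an a.e. limit $R_b$, and $\U_{v^b}=R_b\U_v$.

\textsc{Step 3: $\ln R$ is linear.} Given $\F_T$, the increment $a=\xi_{T+t}-\xi_T$ has density at least $r_T(a)$ with respect to $\P(\xi_t\in\mathrm da)$. Also $r_{T+t}(b)=r_T(a+b)/r_T(a)$. Therefore
\[
\W_v\Big[\int|r_T(a+b)-r_T(a)r_T(b)|\,\P(\xi_t\in\mathrm da)\Big]\le\W_v\big[|r_{T+t}(b)-r_T(b)|\big],
\]
and the right side tends to $0$ as $T\to\infty$. Let $Q=(1,2)\times\R^N$. By \eqref{eq:minor}, for each $b$ and a.e. $\omega$, we have $R_{a+b}=R_aR_b$ for a.e. $a\in Q$. Take $\phi\in C_c^\infty(Q)$ with integral $1$. Then for each $b$, almost everywhere,
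\[
\ln R_b=\psi(b):=\int(\ln R_{a+b}-\ln R_a)\,\phi(a)\d a .
\]
For a.e. $\omega$ the function $\psi$ is smooth, and $\psi(a+b)=\psi(a)+\psi(b)$ for $a\in Q$ and all $b$. Differentiating in $a$ shows that $\psi$ is linear. So $R_{(t,x)}=\e^{\hat p\cdot x-\tau t}$ for some random $\hat p$ and $\tau$.

\textsc{Step 4: the Hamilton--Jacobi equation and the constraint.} Let $\phi\in C_c(\R^N)$. Given $\F_k$, the variable $\e^{G^v_{k+1}-G^v_k}\phi(Y_{k+1}-Y_k)$ has conditional mean $\e\int r_k(1,y)\phi(y)\P(Y_1\in\mathrm dy)$. This converges to $\zeta(\phi)$, where
\[
\zeta(\mathrm dy)=\e^{1-\tau+\hat p\cdot y}\,\P(Y_1\in\mathrm dy).
\]
Since $G^v_{k+1}-G^v_k\to0$, the martingale law of large numbers shows that the averages of $\phi(Y_{k+1}-Y_k)$ converge to $\zeta(\phi)$. Using Lemma~\ref{lem:freq} and separability, we get for a.e. $\omega$
\[
\zeta(\phi)\le1+\ln\E\,\e^{\phi(Y_1)}\qquad\text{for all }\phi\in C_c(\R^N).
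\]
Let $\phi$ tend monotonically to the constants $\pm M$, and then let $M\to\infty$. This gives $\zeta(\R^N)=1$, that is, $\tau=1+H(\hat p)$. The inequality now extends to bounded continuous $\phi$, and the variational formula for relative entropy gives $\I(\hat p)\le1$. Hence $\hat p=p$, and \eqref{eq:cov} is proved.

\textsc{Step 5.} By the Markov property of $\W_v$, the image of $\U_v$ under $\omega\mapsto(\omega|_{[0,n]},\theta_n\omega)$ is $\e^n\,\P(\mathrm d\omega)\,\U_{v^{\xi_n(\omega)}}(\mathrm d\omega')$. Inserting \eqref{eq:cov} gives \eqref{eq:product}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

We may assume $v$ nontrivial. By \eqref{eq:cov}, $\W_{v^b}$-a.e. the quotient $v(\xi_t)/v^b(\xi_t)$ tends to $\e^{\ell_p(b)}\ge\e^{\Lambda(b)}$. Lemma~\ref{lem:comp}, applied to all translates of $v$, yields
\begin{equation}\label{eq:mono}
v(a+b)\le\max\{1,\e^{-\Lambda(b)}\}\,v(a).
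\end{equation}
This is the stated inequality. If $y\perp\dom H$, apply it with $b=\pm y$. \hfill$\Box$

\medskip
Two consequences will be used often. First, $v^b\le v$ whenever $\Lambda(b)\ge0$. Second, $\ln v$ is $C_0$-Lipschitz, so the set of solutions is compact for locally uniform convergence.

\section{Exponentially decaying kernels}\label{sect:exp}

We now assume that $0$ is an interior point of $\dom H$. Put $b_0=(1,\E Y_1)$. By Jensen's inequality $\ell_p(b_0)\ge1$, so $\Lambda(b_0)=1$. Put also $\xi_T^*=\sup_{s\le T}|\xi_s|$. For some $\delta_0>0$ and all integers $T$,
\begin{equation}\label{eq:expmom}
\E\,\e^{\delta_0\xi_T^*}\le\e^{CT}.
\end{equation}
Fix $\beta<1$, and let $\mathcal S_\beta$ be the compact set of solutions with $v(0)\le\beta$. \emph{All constants in this section are uniform in $v\in\mathcal S_\beta$ and $p\in K$.} The letters $k,n,T$ denote integers, and $\negl$ means $O(T^{-j})$ for every $j$. The main objects are
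\[
S_t=\ell_p(\xi_t),\qquad\Delta_n=\Big(\min_{1\le k\le n}S_k\Big)^+,\qquad\Delta_\infty=\lim_n\Delta_n .
\]
Here $p$ is the fixed parameter under $\P^p$, and $p=p(\omega)$ under $\U_v$.

\subsection{Properties of $S$}

\begin{lem}\label{lem:cyclic}
Suppose that the first $T$ increments of $S$ are integrable and exchangeable under a finite measure. Let $\mathcal T_k$ be generated by $S_k,\dots,S_T$ and the unordered collection of the first $k$ increments. Then $S_k/k$, $1\le k\le T$, is a backward $(\mathcal T_k)$-martingale, and the conditional mean of $\Delta_k$ given $\mathcal T_k$ is $S_k^+/k$.
\end{lem}

\begin{proof}
The first assertion is standard. For the second, it suffices to show that the values of $\Delta_k$ on the $k$ cyclic permutations of the increments add up to $S_k^+$. If $S_k\le0$ they all vanish. Otherwise extend the increments periodically and put $m_j=\inf_{i\ge j}S_i$. The value on the $j$-th permutation is $m_{j+1}-m_j$, and $m_k-m_0=S_k$.
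\end{proof}

Let $\mathcal G(T,r)$ be the event that
\[
\Lambda(\xi_s)\ge S_s-r\quad\text{and}\quad S_{k+1}-S_s\le r\qquad\text{whenever }0\le k\le s\le k+1\le T .
\]

\begin{lem}\label{lem:walk}
\emph{(a)} For $D\ge T\ge1$, $\ \P^p\big(\mathcal G(T,r)^c,\ \xi_T^*\le D\big)\le CD^{N+1}\e^{-r}$.

\emph{(b)} $\P^p\big(|S_k|\le T^{1/3}\text{ for all }T\le k\le2T\big)=\negl$.

\emph{(c)} For large $n$ there is an event $\mathcal C_n$, depending on $p$ and on the path up to time $n$, such that $\P^p(\mathcal C_n)\ge n^{-2}$, and on $\mathcal C_n$
\[
\Delta_n\ge\frac1n,\qquad n^{1/3}\le S_n\le2n,\qquad\inf_{s\le n}\Lambda(\xi_s)\ge-C\ln n,\qquad\Lambda(\xi_n)\ge\frac{n^{1/3}}2 .
\]
\end{lem}

\begin{proof}
(a) The forms $\ell_{p'}$, $p'\in K$, make up a bounded subset of $\R^{1+N}$. So there is a set $K_D\subset K$, with at most $CD^{N+1}$ points, such that
\begin{equation}\label{eq:net}
\min_{p'\in K_D}\ell_{p'}(a)\le\Lambda(a)+1\qquad\text{for }|a|\le D .
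\end{equation}
Each $\exp(S_s-\ell_{p'}(\xi_s))$ is a $\P^p$-martingale of mean $1$, and Doob's inequality handles the first condition in $\mathcal G$. The choice $p'=0$ gives
\begin{equation}\label{eq:up}
\P^p\Big(\sup_{s\le n}S_s>r\Big)\le\e^{n-r}.
\end{equation}
By time reversal, $\sup_{s\le1}(S_1-S_s)$ has the same law as $\sup_{s\le1}S_s$. This handles the second condition.

(b) We first show that
\begin{equation}\label{eq:anti}
\P^p(|S_n|\le c\sqrt n)\le\tfrac12\qquad\text{for large }n .
\end{equation}
We have $\E^pS_1=1-\I(p)\ge0$. For $|p|\le p_0$ with $p_0$ small, this mean is at least $1/2$ and the variance is bounded, so Chebyshev's inequality applies. For $|p|\ge p_0$, \eqref{eq:minor} shows that $S_1$ gives mass at most $1-c$ to every interval of length $p_0$. The Kolmogorov--Rogozin inequality \cite[Chapter III]{Pe} then bounds the mass that $S_n$ gives to an interval of length $l\ge1$ by $Cl/\sqrt n$. This proves \eqref{eq:anti}. Cutting $[T,2T]$ into blocks of length $CT^{2/3}$ now bounds the probability in (b) by $2^{-cT^{1/3}}$.

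(c) By \eqref{eq:anti}, $\E^pS_n^+\ge\frac12\E^p|S_n|\ge c\sqrt n$. With \eqref{eq:up} this gives $\E^p[S_n;\,n^{1/3}\le S_n\le2n]\ge c\sqrt n$. By Lemma~\ref{lem:cyclic},
\[
\E^p\big[\Delta_n;\ \Delta_n\ge1/n,\ n^{1/3}\le S_n\le2n\big]\ge cn^{-1/2}.
\]
Since $\Delta_n\le S_1^+$ has bounded second moment, the event in this formula has probability at least $c/n$. Let $\mathcal C_n$ be its intersection with $\mathcal G(n,(4N+7)\ln n)$.

The entropy inequality and \eqref{eq:expmom} give $\delta_0\E^p\xi_n^*\le n\I(p)+Cn\le Cn$. By (a) with $D=n^4$, taking the intersection removes probability at most $Cn^{-3}$. The bounds on $\Lambda$ follow from the definition of $\mathcal G$.
\end{proof}

\subsection{A large deviation bound}

Let $v\in\mathcal S_\beta$ be nontrivial. Write $\U=\U_v$, $G^a=G_\infty^{v^a}$ and $\kappa(a)=\U[\e^{-G^a}]$. By \eqref{eq:cov} and \eqref{eq:mono},
\begin{equation}\label{eq:repr}
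v(a)=\U\big[\e^{-\ell_p(a)-G^a}\big],\qquad G^{a+b}\le G^a\quad\text{if }\Lambda(b)\ge0 .
\end{equation}
In particular $\kappa(a)\le\e^{C_0|a|}$.

\begin{lem}\label{lem:poly}
We have $g(v(a))\le C\e^{-c\Lambda(a)}$ and $\kappa(a)\le C(1+|a|)^C$. Consequently $v(a)\le C(1+|a|)^C\e^{-\Lambda(a)}$.
\end{lem}

\begin{proof}
As $s\to\infty$, $v^{sb_0}$ decreases to a solution which is invariant along $b_0$. Since $b_0$ is interior to $\{\Lambda\ge0\}$, this limit is constant by \eqref{eq:mono}, and hence zero. By Dini's theorem, $v(sb_0)\to0$ uniformly on $\mathcal S_\beta$.

By the law of large numbers, there is $t_0$ with $\E\exp(t_0-C_0|\xi_{t_0}-t_0b_0|)>2$. As $\ln v$ is $C_0$-Lipschitz,
\[
\frac{v(a)}{v(a+t_0b_0)}\ge\E\exp\Big(t_0-C_0|\xi_{t_0}-t_0b_0|-\int_0^{t_0}g\big(\min\{1,v(a)\e^{C_0|\xi_s|}\}\big)\d s\Big).
\]
The right side exceeds $2$ when $v(a)$ is small. Hence $v(sb_0)\le C\e^{-cs}$ for $s\ge0$. If $\Lambda(a)>0$, then $v(a)\le v(sb_0)$ for $s=\Lambda(a)/(C_0|b_0|)$. With \eqref{eq:g}, the first bound follows.

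Now take $a=C'(\ln n)b_0$ with $C'$ large. On $\mathcal C_n$, the first bound gives $\int_0^ng(v(a+\xi_s))\d s\le1$. Also $\Lambda(a+\xi_n-cn^{1/3}b_0)\ge0$ there, for a small $c$. By \eqref{eq:product} and \eqref{eq:repr},
\[
n^C\ge\kappa(a)\ge\e^{-1}n^{-2}\,\kappa(cn^{1/3}b_0).
\]
Since $\kappa(b)\le\kappa(sb_0)$ whenever $s\ge C_0|b|$, the function $\kappa$ grows at most polynomially. The last assertion follows from \eqref{eq:repr}.
\end{proof}

We introduce the finite measures
\[
\pi_T=\exp\Big(-\int_T^\infty g(v(\xi_s))\d s\Big)\,\U .
\]
They increase from $\pi_0=\W_v$ to $\U$, and $\pi_T=\e^Tv(\xi_T)\P\le\e^T\P$ on $\F_T$. If $E$ depends only on $p$ and on the path up to time $T$, then \eqref{eq:product} gives
\begin{equation}\label{eq:piT}
\pi_T(E)=\int\E^{p(\omega')}\big[\e^{-G^{\xi_T}(\omega')};E\big]\d\U(\omega').
\end{equation}
The weight depends on $Y|_{[0,T]}$ only through $Y_T$. So the first $T$ increments of $S$ are exchangeable under $\pi_T$, and Lemma~\ref{lem:cyclic} applies. Put
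\[
M(T)=\pi_T(\Omega),\qquad m(T)=\frac{\pi_T[S_T^+]}T=\pi_T[\Delta_T],\qquad w_T=(\ln T)^2 .
\]

\begin{lem}\label{lem:negl}
We have $M(T)+m(T)\le CT^C$. Moreover, the following three quantities are $\negl$:
\begin{gather*}
\pi_T\big[1+\xi^*_T;\ \mathcal G(T,w_T)^c\big],\qquad\pi_{2T}\big(|S_k|\le T^{1/3}\text{ for all }T\le k\le2T\big),\\
\max_{0\le n\le T}\pi_n\Big(\min_{n\le k\le T}S_k<-w_T\Big).
\end{gather*}
\end{lem}

\begin{proof}
By \eqref{eq:expmom}, there is $C_1\ge1$ with $\e^T\E[1+\xi_T^*;\,\xi_T^*>C_1T]\le C\e^{-T}$. On the complementary event, \eqref{eq:piT}, \eqref{eq:repr} and Lemma~\ref{lem:poly} give
\[
\pi_T(E,\ \xi_T^*\le C_1T)\le\kappa(C_0C_1Tb_0)\sup_{p\in K}\P^p(E,\ \xi^*_T\le C_1T),
\]
with $\kappa(C_0C_1Tb_0)\le CT^C$. Together with Lemma~\ref{lem:walk}, this proves everything except the last estimate.

For $n\le k\le T$ we have $\pi_n\le\pi_k$ and $S_k\ge\Lambda(\xi_k)$. Using \eqref{eq:net} and $\E\,\e^{-\ell_{p'}(\xi_k)}=\e^{-k}$, we obtain
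\[
\pi_n(S_k<-w_T)\le\e^k\,\P(\Lambda(\xi_k)<-w_T)\le C\e^{-T}+CT^{N+1}\e^{-w_T}.
\]
It remains to sum over $k$.
\end{proof}

\subsection{The boundary layer}

Up to negligible errors, $S$ stays above $-w_T$, and the nonlinearity acts only when $S\le3w_T$. We now estimate the effect of the layer between these levels.

\begin{lem}\label{lem:boot}
We have $m(2^j)\le C$, $\ M(T)\le CT^{2/3}$ and $m(2T)\le m(T)+CT^{-1/4}$.
\end{lem}

\begin{proof}
Let $T$ be large and $w=w_{2T}$. We first prove
\begin{align}
m(2T)&\le m(T)+3wM(2T)/T+\negl,\label{eq:b1}\\
M(T)&\le2T^{2/3}\big(m(2T)+2wM(2T)/T\big)+\negl.\label{eq:b2}
\end{align}
Let $\sigma$ be the largest $k\in[T,2T]$ with $S_k\le3w$, or $T$ if there is none. Optional stopping of the backward martingale gives
\[
m(2T)=\pi_{2T}\Big[\frac{S_\sigma}\sigma;\ S_{2T}>0\Big]\le\frac{3w}TM(2T)+\pi_{2T}\Big[\frac{S_T}T;\ \min_{T\le k\le2T}S_k>3w\Big].
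\]
On the last event intersected with $\mathcal G(2T,w)$, we have $\Lambda(\xi_s)\ge w$ for $s\in[T,2T]$. There, by Lemma~\ref{lem:poly}, $\mathrm d\pi_{2T}/\mathrm d\pi_T\le\exp(CT\e^{-cw})=1+\negl$. Lemma~\ref{lem:negl} now gives \eqref{eq:b1}.

Let $E'\in\mathcal T_{2T}$ be the event that $S_{2T}\ge-w$ and the first $2T$ increments are all at most $w$. Let
\[
E=E'\cap\Big\{\min_{T\le k\le2T}S_k\ge-w,\ \max_{T\le k\le2T}S_k>T^{1/3}\Big\}.
\]
By Lemma~\ref{lem:negl}, $M(T)\le\pi_T(E)+\negl\le\pi_{2T}(E)+\negl$. This time let $\sigma$ be the largest $k\in[T,2T]$ with $S_k\notin[-w,T^{1/3}]$, or $T$ if there is none. Then $S_\sigma\ge-2w$ on $E'$, and $S_\sigma>T^{1/3}$ on $E$. Hence
\[
\frac{T^{1/3}}{2T}\,\pi_{2T}(E)\le\pi_{2T}\Big[\frac{S_\sigma}\sigma+\frac{2w}T;E'\Big]=\pi_{2T}\Big[\frac{S_{2T}}{2T}+\frac{2w}T;E'\Big],
\]
which proves \eqref{eq:b2}.

Put $q(T)=m(T)+T^{-3/4}M(T)$, and restrict $T$ to powers of $2$. The two inequalities imply
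\[
m(2T)-m(T)+T^{-3/4}M(T)\le CT^{-1/12}\big(1+q(2T)\big),
\]
and the same bound holds for $T^{-3/4}M(T)$ alone. So if $q(T)\le CT^\gamma$ with $\gamma>0$, summation gives $q(T)\le C(1+T^{\gamma-1/13})$. Starting from Lemma~\ref{lem:negl}, finitely many repetitions show that $q$ is bounded.

Then \eqref{eq:b2} gives $M(T)\le CT^{2/3}$ for powers of $2$, and for all $T$ because $M$ is nondecreasing. The last assertion follows from \eqref{eq:b1}.
\end{proof}

\begin{lem}\label{lem:layer}
The event $E_T=\{\min_{k\le T}S_k\ge-w_T,\ \min_{T/2\le k\le T}S_k\le w_T\}$ satisfies $\pi_T(E_T)\le CT^{-1/4}$.
\end{lem}

\begin{proof}
Let $T$ be large, $n=\lceil(2w_T)^3\rceil$ and $E=\mathcal C_n\cap\theta_n^{-1}E_T$. On $\mathcal C_n$ we have $\Lambda(\xi_n)\ge0$, and so $v^{\xi_n}\le v$. Thus \eqref{eq:product} gives
\[
\pi_{T+n}(E)\ge n^{-2}\,\pi_T(E_T).
\]
Let $\sigma$ be the largest $k\in[T/2,T+n]$ with $S_k\le3n$. On $E$ such a $k$ exists, and $\Delta_\sigma\ge\Delta_{T+n}\ge1/n$. Since $\{\sigma=k\}\in\mathcal T_k$, Lemma~\ref{lem:cyclic} yields
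\[
\frac{\pi_{T+n}(E)}n\le\sum_k\pi_{T+n}[\Delta_k;\sigma=k]=\sum_k\pi_{T+n}\Big[\frac{S_k^+}k;\sigma=k\Big]\le\frac{6n}TM(T+n).
\]
Hence $\pi_T(E_T)\le Cn^4T^{-1/3}\le CT^{-1/4}$.
\end{proof}

\subsection{The representing measure}

For a nontrivial $v$ and a Borel set $\Gamma\subset K$, define
\[
\mu_v(\Gamma)=\U_v[\Delta_\infty;\ p\in\Gamma].
\]
For $v\equiv0$ put $\mu_v=0$. By \eqref{eq:cov},
\begin{equation}\label{eq:mucov}
\mathrm d\mu_{v^a}(p)=\e^{-\ell_p(a)}\d\mu_v(p).
\end{equation}

\begin{proposition}\label{prop:trace}
For nontrivial $v\in\mathcal S_\beta$, we have $S_k\to+\infty$ $\U_v$-a.e., the measure $\mu_v$ is finite, and
\[
\Big|\mu_v(K)-\e^T\,\E\big[(1-L(Y_T/T))^+v(\xi_T)\big]\Big|\le CT^{-1/5}.
\]
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:negl} and \ref{lem:layer} give $\pi_0(\min_{T/2\le k\le T}S_k\le w_T)\le CT^{-1/4}$. The Borel--Cantelli lemma along $T=2^j$ proves the first assertion.

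Put $T_j=2^jT$. Since $m(T_j)\ge\pi_{T_j}[\Delta_\infty]$, and the latter increases to $\mu_v(K)$, Lemma~\ref{lem:boot} gives
\[
\mu_v(K)\le m(T)+CT^{-1/4}.
\]
Conversely, $m(T)\le\mu_v(K)+\pi_T[\Delta_T;\,\Delta_T>\Delta_\infty]$. The part of the last term where $S_1>w_T$ is $\negl$. On the remaining part, $\Delta_T\le w_T$, the walk is positive at times $1,\dots,T$, and $S_k\le w_T$ for some $k>T$. So for some $j\ge1$, either $E_{T_j}$ occurs or $\min_{T\le k\le T_j}S_k<-w_{T_j}$. Therefore
\[
m(T)\le\mu_v(K)+Cw_T\sum_{j\ge1}T_j^{-1/4}+\negl\le\mu_v(K)+CT^{-1/5}.
\]
Finally, $0\le S_T^+-\Lambda(\xi_T)^+\le w_T$ on $\mathcal G(T,w_T)$. So $m(T)$ differs from $\pi_T[\Lambda(\xi_T)^+]/T$ by at most $w_TM(T)/T+\negl$. Lemma~\ref{lem:K} completes the proof.
\end{proof}

Apply this to all translates of $v$ and use \eqref{eq:mucov}. We obtain \eqref{eq:formula} with $\mu=\mu_v$, for every $v\not\equiv1$. For fixed $(t,x)$ and $n$, the expression under the limit is continuous in $v$, and the convergence is locally uniform on $\{v\not\equiv1\}$. Since exponentials span a dense subspace of $C(K)$, formula \eqref{eq:formula} determines $\mu_v$, and
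\begin{equation}\label{eq:cont}
v\mapsto\mu_v\ \text{ is weakly continuous on }\{v\not\equiv1\}.
\end{equation}

\section{Classification}\label{sect:class}

In the first two subsections we keep the assumption $0\in\mathop{\rm int}\dom H$.

\subsection{Uniqueness}

\begin{proposition}\label{prop:unique}
If $v$ is nontrivial, then $\mu_v\ne0$. If $v,\tilde v$ are nontrivial and $\mu_v\le\mu_{\tilde v}$, then $v\le\tilde v$.
\end{proposition}

\begin{proof}
We reconstruct $\U=\U_v$ from $\mu_v$. Let
\[
V_p(r)=\sum_{j\ge0}\P^p\Big(S_j=\min_{i\le j}S_i>-r\Big)
\]
be the renewal function of the weak descending ladder heights. It is finite because $S_1$ is not a.s. zero. It vanishes for $r\le0$ and is at least $1$ for $r>0$. Put $\mu'(\Gamma)=\U(S_k>0\text{ for all }k\ge1,\ p\in\Gamma)$.

Since $S_k\to+\infty$ a.e., there is a last time $j$ at which the walk attains its minimum. Decomposing according to $j$ and using \eqref{eq:product}, we find
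\[
\U\Big(\inf_{k\ge0}S_k>-r,\ p\in\Gamma\Big)=\int_\Gamma V_p(r)\d\mu'(p).
\]
Write $\Delta_\infty=\int_0^\infty\mathbf 1\{\inf_{k\ge1}S_k>s\}\d s$ and apply \eqref{eq:product} at time $1$. This gives
\[
\mathrm d\mu_v=\chi\d\mu',\qquad\chi(p)=\E^p\int_0^{S_1^+}V_p(r)\d r\in(0,\infty].
\]
As $\mu_v$ is finite, $\mu'=\chi^{-1}\mu_v$, with the convention $1/\infty=0$.

Now let $E$ depend on $p$ and on the path up to time $n$. Applying \eqref{eq:product} at time $n$,
\[
\U\Big(E,\ \inf_kS_k>-r\Big)=\int_K\E^p\Big[V_p(r+S_n);\ E,\ \min_{k\le n}S_k>-r\Big]\frac{\mathrm d\mu_v(p)}{\chi(p)} .
\]
Such events $E$ form a generating algebra. The sets $\{\inf_kS_k>-r,\ V_p(r)/\chi(p)\le j\}$, $r,j\in\mathbb N$, have finite measure and cover $\U$-almost all of $\Omega$. Hence $\mu_v=0$ would force $\U_v=0$, which is false. Likewise $\mu_v\le\mu_{\tilde v}$ implies $\U_v\le\U_{\tilde v}$.

In that case $\W_v\ll\W_{\tilde v}$. So $\W_v$-a.e. both $G^v_\infty$ and $G^{\tilde v}_\infty$ are finite, and $D^v_t/D_t^{\tilde v}\to\mathrm d\W_v/\mathrm d\W_{\tilde v}$. It follows that
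\[
\frac{v(\xi_t)}{\tilde v(\xi_t)}\longrightarrow\frac{\mathrm d\U_v}{\mathrm d\U_{\tilde v}}\le1\qquad\W_v\text{-a.e.}
\]
Lemma~\ref{lem:comp} gives $v(0)\le\tilde v(0)$. By \eqref{eq:mucov}, the same argument applies to all translates.
\end{proof}

\subsection{Existence}

Let $K'=\bigcup_{0\le s<1}sK$, a dense subset of $K$.

\begin{lem}\label{lem:exist}
Every nonzero finite measure with finite support in $K'$ is of the form $\mu_v$.
\end{lem}

\begin{proof}
Write the measure as $\sum_ic_i(1-\I(p_i))\delta_{p_i}$ with $c_i>0$; this is possible since $\I<1$ on $K'$. Put $e_i=c_i\e^{-\ell_{p_i}}$, so that $(\partial_t+\mathcal L+1)e_i=0$. By \eqref{eq:ray}, there are $\gamma\in(1,1+\alpha]$ and $\delta>0$ with $(\partial_t+\mathcal L+1)e_i^\gamma\le-\delta e_i^\gamma$ for all $i$. Since $u-Cu^\gamma\le f(u)\le u$, for large $M$ the functions
\[
\underline v=\Big(\sum_ie_i-M\sum_ie_i^\gamma\Big)^+\ \le\ \overline v=\min\Big\{1,\sum_ie_i\Big\}
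\]
are a subsolution and a supersolution.

Let $v_T$ solve the equation for $t\le T$ with $v_T(T,\cdot)=\overline v(T,\cdot)$. Then $\underline v\le v_T\le\overline v$, and $v_T$ decreases with $T$. As $f(u)/u$ is nonincreasing, $\min\{1,\e^{C_0|y|}v_T\}$ is a supersolution, so it dominates $v_T(\cdot+y)$. Thus the $v_T$ are equi-Lipschitz in $x$, and equicontinuous in $t$ by Duhamel's formula. Their limit $v$ is a solution with $\underline v\le v\le\overline v$.

For each $a$,
\[
\e^n\,\E\Big[\frac{\Lambda(\xi_n)^+}n\,v(a+\xi_n)\Big]=\sum_ie_i(a)\,\E^{p_i}\Big[\frac{\Lambda(\xi_n)^+}n\cdot\frac v{\sum_je_j}(a+\xi_n)\Big].
\]
Under $\P^{p_i}$ we have $Y_n/n\to DH(p_i)$, so $\Lambda(\xi_n)/n\to1-\I(p_i)>0$. Hence every $e_j(a+\xi_n)$ tends to $0$, and the last quotient tends to $1$. Both factors are at most $1$. By \eqref{eq:formula}, $\mu_v$ is the given measure.
\end{proof}

\subsection{Conclusion}

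\begin{theorem}\label{thm:main}
Assume Hypotheses 1, 2 and 3. For each entire solution $u\not\equiv1$ of \eqref{eq:0}, the limit in \eqref{eq:formula} exists and defines a unique finite nonnegative measure $\mu$ on $K$. The map $u\mapsto\mu$ is a homeomorphism from the set of these solutions, with locally uniform convergence, onto the set of all such measures, with weak convergence. Its inverse $\mu\mapsto u_\mu$ has the following properties.
\begin{enumerate}
\item[\emph{(i)}] The translate $u_\mu(\cdot+s,\cdot+y)$ corresponds to the measure $\e^{p\cdot y+(1+H(p))s}\d\mu(p)$. In particular $u_{\delta_p}$ is a function of $p\cdot x+(1+H(p))t$.
\item[\emph{(ii)}] $\max\{u_{\mu_1},u_{\mu_2}\}\le u_{\mu_1+\mu_2}\le u_{\mu_1}+u_{\mu_2}$.
\item[\emph{(iii)}] Every entire solution is a locally uniform limit of solutions $u_{\mu_j}$, with $\mu_j$ finitely supported in $K'$.
\end{enumerate}
\end{theorem}

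\begin{proof}
Let $\mathcal V$ be the linear span of $\dom H$. By Theorem~\ref{thm:general}, entire solutions depend on $x$ only through its orthogonal projection on $\mathcal V$.

If $\mathcal V=\{0\}$, then $L\equiv0$. The solutions $u\not\equiv1$ of $u'=f(u)$ are parametrized continuously and monotonically by $\lim_{n\to\infty}\e^nu(-n)\in[0,\infty)$, and all the assertions are elementary.

Otherwise we replace $Y$ by its projection on $\mathcal V$. This process satisfies Hypothesis 1 and has Hamiltonian $H|_{\mathcal V}$. The set $K$ and formula \eqref{eq:formula} are unchanged. We may therefore assume $0\in\mathop{\rm int}\dom H$.

The map $v\mapsto\mu_v$ is continuous by \eqref{eq:cont} and injective by Proposition~\ref{prop:unique}. Its range is dense by Lemma~\ref{lem:exist}. Suppose that $\mu_{v_j}\to\mu$, and let $v$ be the limit of a subsequence of $(v_j)$. We claim that $v\not\equiv1$.

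If $v\equiv1$, then along this subsequence there are $s_j\to\infty$ with $v_j(s_jb_0)=1/2$. The translates $v_j(\cdot+s_jb_0)$ have a nontrivial limit point. By \eqref{eq:mucov}, their measures have mass at most $\e^{-s_j}\mu_{v_j}(K)\to0$. This contradicts \eqref{eq:cont} and Proposition~\ref{prop:unique}.

So $v\not\equiv1$ and $\mu_v=\mu$. The range is therefore closed and the inverse is continuous.

Property (i) is \eqref{eq:mucov}, together with injectivity. The first inequality in (ii) is Proposition~\ref{prop:unique}. The second holds for the solutions constructed in Lemma~\ref{lem:exist}, because $\overline v$ is subadditive in the measure and a sum of two solutions, truncated at $1$, is a supersolution. It extends to all measures by continuity. Density gives (iii) for $u\not\equiv1$, and $1$ is the limit of $u_{j\delta_0}$ as $j\to\infty$.
\end{proof}

\section{Further results and comments}\label{sect:comments}

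\subsection{Explicit examples}

The table describes $K$ for some radial kernels with $A=0$ and $B=0$. Here $0<s<2$ and $0<\gamma<1$.

\begin{center}
\begin{tabular}{l@{\qquad}l}
\hline
\textbf{Kernel}&$K$\\
\hline
$\mathbf 1_{|y|\le1}$, \ $\e^{-|y|^2}$, \ $\e^{-|y|}$&a ball, with $\I=1$ on its boundary\\[3pt]
$c\,\e^{-|y|}|y|^{-N-s}$, \ $N+2s>3$, \ $c$ small&$\overline B_1=\dom H$, with $\I<1$ throughout\\[3pt]
$|y|^{-N-s}$, \ $\e^{-|y|^\gamma}$&$\{0\}$\\
\hline
\end{tabular}
\end{center}

In the second line there is a threshold value of $c$ at which $\I=1$ on $\partial B_1$. If also $N+2s\le5$, the critical walk $S$ then has infinite variance. The same formula \eqref{eq:formula} applies in all these cases.

\subsection{Travelling fronts}

\begin{corollary}
Assume Hypotheses 1, 2 and 3, and let $\mathbf c\in\R^N$. The solutions $0<u<1$ of the form $\phi(x-\mathbf ct)$ are exactly the $u_\mu$ with $\mu\ne0$ carried by
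\[
\{p\in K:\ 1+H(p)+p\cdot\mathbf c=0\}.
\]
For each unit vector $e$ and each $c\in\R$ there is, up to translation, at most one solution $0<u<1$ of the form $\phi(x\cdot e-ct)$. No monotonicity or behaviour at infinity is assumed.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}(i), $u_\mu$ is invariant under the translation $(s,y)$ if and only if $p\cdot y+(1+H(p))s=0$ $\mu$-a.e. This proves the first assertion.

For a planar front, $\mu$ is carried by the points $-\lambda e\in K$ at which $1+H(-\lambda e)-c\lambda=0$. This function of $\lambda$ is convex and positive at $0$, so its zeros all have the same sign. By \eqref{eq:ray}, at most one of them corresponds to a point of $K$. Thus $\mu$ is a multiple of a fixed Dirac mass, and changing the multiple translates $u$.
\end{proof}

\subsection{Cases not covered}

Hypothesis 3 fails when the tail is fat in one direction and exponentially thin in the opposite one. Theorem~\ref{thm:general} and Proposition~\ref{prop:structure} still hold there, but we have not proved the classification. Purely atomic L\'evy measures with $A=0$ are excluded by Hypothesis 1. The lower bounds on $g$ in \eqref{eq:g} are used only in Steps 1 and 2 of Proposition~\ref{prop:structure}, and we do not know how far they can be relaxed.

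\end{document}
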